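\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{stmod}{\bf Steinberg module}
\newtheorem*{outline}{\bf Outline}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\inv}{inv}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
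\newcommand{\CC}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}

\title{Representation stability for the high-dimensional rational cohomology of congruence subgroups of $\SL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma_n(N)\subset\SL_n(\Z)$ be the principal congruence subgroup of level $N\geq3$. We prove that, for every $k$, the groups $\HH^{\binom n2-k}(\Gamma_n(N);\Q)$ are representation stable as $n$ grows. Their generation degree lies between $2k$ and $6k$, whatever the level. This is the rational form of the finite generation conjectured by Miller--Nagpal--Patzt. We also prove the corresponding generation theorem for every finite-index subgroup of $\SL_n(\Z)$.
\end{abstract}
\tableofcontents

\section{Introduction}

The rational cohomology of arithmetic groups stabilizes in low degrees. In high degrees, where it is tied to automorphic forms and to the rank filtration of algebraic $K$-theory, it is much less understood. For a finite-index subgroup $\Gamma\subset\SL_n(\Z)$, the highest degree that can occur is $\binom n2$ \cite{BS73}. We call $\HH^{\binom n2-k}(\Gamma;\Q)$ the \emph{codimension-$k$ cohomology} of $\Gamma$.

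For large subgroups one expects it to vanish. Church--Farb--Putman \cite{CFP14} conjectured that
\begin{equation}\label{CFP}
\HH^{\binom n2-k}(\SL_n(\Z);\Q)=0\quad\text{for }n\geq k+2.
\end{equation}
This was proved for $k=0,1,2$ in \cite{LS76,CP17,BMPSW}, and for all $k$ in a recent preprint of Deng \cite{Den26}. For the Hecke congruence subgroup $\Gamma_{0,n}(p)$, Abdelnaim \cite{Abd26} proved vanishing in codimension $0$ when $p\leq 6n-14$. Abdelnaim--Miller \cite{AM26} proved it in codimensions $1$ and $2$ when $n$ is large compared to $p$.

For general subgroups there is no such vanishing. Already the top cohomology of
\[\Gamma_n(N)=\ker\big(\SL_n(\Z)\longrightarrow\SL_n(\Z/N)\big)\]
grows rapidly with $n$ \cite{LS76,MPP21}. Church--Farb--Putman expected some stability pattern to survive, and Miller--Nagpal--Patzt \cite[Section 6]{MNP20} made this precise. Fix $k$ and $N\geq3$, and let $G_n\subset\GL_n(\Z/N)$ be the group of matrices of determinant $\pm1$. Borel--Serre duality makes $M_n=\HH^{\binom n2-k}(\Gamma_n(N);\Q)$ into a $G_n$-representation and provides equivariant maps $M_{n-1}\to M_n$. The \emph{generation degree} of this sequence is the least $d$ such that
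\[\Ind_{G_{n-1}}^{G_n}M_{n-1}\longrightarrow M_n\]
is surjective for all $n>d$. The sequence is \emph{representation stable} if its generation degree is finite. Miller--Nagpal--Patzt conjectured representation stability in every codimension and at every prime level. They proved it for $k=0$, and for $k=1$ at level $3$.

The goal of this paper is to prove it for all $k$ and all $N$, in a range that does not depend on $N$.

\begin{atheorem}\label{thA}
Let $N\geq3$ and $k\geq0$. The sequence $\HH^{\binom n2-k}(\Gamma_n(N);\Q)$ has generation degree at most $6k$.
\end{atheorem}

A linear bound is the best possible.

\begin{atheorem}\label{thB}
Let $N\geq3$ and $k\geq0$. The sequence $\HH^{\binom n2-k}(\Gamma_n(N);\Q)$ has generation degree at least $2k$.
\end{atheorem}

The conjecture in \cite{MNP20} also concerns integral coefficients and higher syzygies. We do not address those two aspects.

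\begin{stmod}
For a free abelian group $V$ of rank $n\geq1$, let $\St(V)$ be the reduced rational homology, in degree $n-2$, of the Tits building of $V\otimes\Q$. Set $\St(0)=\Q$. Borel--Serre duality states that
\[\HH^{\binom n2-k}(\Gamma;\Q)\cong\HH_k(\Gamma;\St(\Z^n)).\]
For a decomposition $V=W\oplus W'$, concatenation of apartments gives a product $\St(W)\otimes\St(W')\to\St(V)$. The case where $W'$ has rank one defines the maps $M_{n-1}\to M_n$. Theorem \ref{thA} is therefore a special case of the following result.
\end{stmod}

\begin{atheorem}\label{thC}
Let $\Gamma\subset\SL_n(\Z)$ have finite index, and let $n>6k$. Then the map
\[\bigoplus_{\Z^n=W\oplus\Z v}\HH_k\big(\Gamma\cap\SL(W);\St(W)\big)\longrightarrow\HH_k\big(\Gamma;\St(\Z^n)\big)\]
is surjective. Here $v\neq0$, and $\SL(W)$ acts on $\Z^n$ fixing $v$.
\end{atheorem}

For $k=0$, this is the theorem of Ash--Rudolph \cite{AR79} that unimodular symbols span the top cohomology. In general, it says that every codimension-$k$ class is a sum of products of a unimodular symbol with a class of rank at most $6k$.

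Besides the product, every summand $W\subset V$ gives a coproduct $\St(V)\to\St(W)\otimes\St(V/W)$. A homology class is \emph{decomposable} if it is a sum of products of classes of smaller rank, and \emph{primitive} if all its proper coproducts vanish; see Definition \ref{def:prim}. Theorem \ref{thC} rests on the next two results.

\begin{atheorem}\label{thD}
Let $N\geq3$, $n\geq1$ and $k\geq0$. Every class in $\HH_k(\Gamma_n(N);\St(\Z^n))$ is the sum of a decomposable class, a primitive class and an $\SL_n(\Z)$-invariant class.
\end{atheorem}

\begin{atheorem}\label{thE}
Let $N\geq3$. Suppose that $n>4k+4$, or that $k=1$ and $n>6$. Then every primitive class in $\HH_k(\Gamma_n(N);\St(\Z^n))$ is $\SL_n(\Z)$-invariant.
\end{atheorem}

The invariant classes are then removed by \eqref{CFP}. This is our only use of Deng's theorem.

\begin{outline}
At level one, the product and coproduct form a commutative Hopf algebra, by work of Ash--Miller--Patzt \cite{AMP24} and Brown--Chan--Galatius--Payne \cite{BCGP24}. The former authors suggested applying this structure to congruence subgroups. Related operations in codimension $0$ appear in work of Kontsevich--Pestun--Tschinkel \cite{KPT}. We set up the structure at level $N$ in Section \ref{sec:prod}.

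In Section \ref{sec:prim}, we prove Theorem \ref{thD} by an elementary argument. A Hopf algebra need not be generated by its primitives, because of Lie brackets in its dual. At level $N$, however, an averaged form of Takeuchi's antipode \cite{Tak71} acts on leading terms by averaging over opposite flags. This operator is a version of the Joyal--Street braiding \cite{JS95}, and it is a strict contraction away from the invariants. A similar use of contractive braidings appears in \cite{BSp94}.

In Sections \ref{sec:aut} and \ref{sec:deg}, we prove Theorem \ref{thE} using Franke's description of automorphic forms \cite{Fra98}. Degree bounds were obtained from that description by Li--Sun \cite{LiS19} and by Deng, who also groups inducing factors by means of constant terms. Deng uses weight bounds for cusp forms of level one, which are not available here. The main difficulty is a long string of characters enclosed by a cusp form on $\GL_2$.

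Finally, in Section \ref{sec:proofs}, we deduce Theorems \ref{thA}, \ref{thB} and \ref{thC}.
\end{outline}

\section{Products and coproducts}\label{sec:prod}

In this section, we add level structures to the sharbly bialgebra of \cite{AMP24} and relate its coproduct to the Borel--Serre boundary. Fix $N\geq3$ and put $R=\Z/N$. From now on we extend scalars from $\Q$ to $\CC$. This does not affect any of the theorems above.

\subsection{Definitions}

Let $X$ be a free $R$-module of rank $n$. A \emph{summand} of $X$ is a free submodule with free quotient. A \emph{flag of length $r$} is a chain of summands $0=F_0\subsetneq\dots\subsetneq F_r=X$, and we write $\gr_iF=F_i/F_{i-1}$. A \emph{splitting} of $F$ is a decomposition $X=X_1\oplus\dots\oplus X_r$ with $F_i=X_1\oplus\dots\oplus X_i$. Let $U_F$ be the group of automorphisms of $X$ that preserve $F$ and act trivially on each $\gr_iF$. It acts simply transitively on the splittings of $F$.

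\begin{definition}
Let $\mathcal C(X)$ be the vector space spanned by symbols $(V,\alpha;v_1,\dots,v_m)$. Here $V$ is a free abelian group of rank $n$, $\alpha\colon V/NV\to X$ is an isomorphism, and the $v_i\in V$ are nonzero. We impose the following relations:
\begin{itemize}
\item isomorphic symbols are equal;
\item a symbol is alternating in the $v_i$ and unchanged by $v_i\mapsto-v_i$;
\item a symbol is zero if the $v_i$ do not span $V\otimes\Q$.
\end{itemize}
The symbol has degree $m-n$. The differential is the alternating sum of the deletions of one vector. We write $\cH(X)=\bigoplus_k\cH_k(X)$ for the homology. All Koszul signs are taken with respect to $m$.
\end{definition}

For fixed $V$, these tuples of vectors form the sharbly resolution of $\St(V)$, which is a flat resolution \cite{LS76}, \cite[Section 2]{AMP24}. The isomorphism classes of pairs $(V,\alpha)$ with $X=R^n$ correspond to $\GL_n(R)/G_n$, and each pair has automorphism group $\Gamma_n(N)$. Hence
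\begin{equation}\label{components}
\cH_k(R^n)\cong\Ind_{G_n}^{\GL_n(R)}\HH_k(\Gamma_n(N);\St(\Z^n)).
\end{equation}
In particular, $\cH(X)$ is finite-dimensional. We call the summands of \eqref{components} its \emph{components}.

\begin{definition}
For $X=X_1\oplus X_2$, the \emph{product} $\mathcal C(X_1)\otimes\mathcal C(X_2)\to\mathcal C(X)$ takes the direct sum of the pairs $(V,\alpha)$ and concatenates the vectors. For a summand $Y\subset X$, the \emph{coproduct} $\Delta_Y\colon\mathcal C(X)\to\mathcal C(Y)\otimes\mathcal C(X/Y)$ is
\[\Delta_Y(V,\alpha;v_1,\dots,v_m)=\sum_W\pm\big(W,\alpha;(v_i)_{v_i\in W}\big)\otimes\big(V/W,\alpha;(\bar v_i)_{v_i\notin W}\big).\]
The sum runs over the summands $W\subset V$ with $\alpha(W/NW)=Y$. The sign is that of the shuffle which moves the vectors in $W$ to the front.
\end{definition}

\begin{lemma}\label{lem:bialg}
These maps induce an associative, graded commutative product and a coassociative coproduct on $\cH$. For $X=X_1\oplus X_2$ and $x_i\in\cH(X_i)$,
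\begin{equation}\label{compat}
\Delta_Y(x_1x_2)=\begin{cases}\Delta_{Y_1}(x_1)\,\Delta_{Y_2}(x_2)&\text{if $Y=Y_1\oplus Y_2$ for summands $Y_i\subset X_i$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Without level structures, these identities and the compatibility with the differential are proved in \cite[Section 2]{AMP24} by matching the terms attached to each $W$. We only have to sort those terms by $\alpha(W/NW)$. A nonzero term has $W$ rationally spanned by some of the $v_i$. For a product of two symbols, this forces $W=(W\cap V_1)\oplus(W\cap V_2)$, which gives \eqref{compat}.
\end{proof}

For a flag $F$, put $\cH(\gr F)=\bigotimes_i\cH(\gr_iF)$. We write $\Delta_F\colon\cH(X)\to\cH(\gr F)$ for the iterated coproduct.

\begin{definition}\label{def:prim}
A class $x\in\cH(X)$ is \emph{primitive} if $\Delta_Yx=0$ for all summands $0\neq Y\neq X$. It is \emph{decomposable} if it is a sum of products for decompositions $X=X_1\oplus X_2$ with $X_1,X_2\neq0$. It is \emph{invariant} if it is fixed by $\SL(X)$.
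\end{definition}

A product of two components lies in a single component, and $\Delta_Y$ sends distinct components to independent subspaces. So the three notions are compatible with \eqref{components} and make sense in $\HH_k(\Gamma_n(N);\St(\Z^n))$.

\subsection{Relation to the boundary}

Let $\Gamma=\Gamma_n(N)$. Let $P$ be the stabilizer of a proper nonzero summand $W\subset\Z^n$, with unipotent radical $U$. Write $\Gamma_P=\Gamma\cap P$, and let $\Gamma_L$ be its image in $P/U$.

\begin{lemma}\label{lem:boundary}
Let $x\in\HH^j(\Gamma)$ correspond to a primitive class under Borel--Serre duality. Then $x$ is killed by restriction followed by integration along the fibre,
\[\HH^j(\Gamma)\longrightarrow\HH^j(\Gamma_P)\longrightarrow\HH^{j-\dim U}(\Gamma_L).\]
\end{lemma}

\begin{proof}
Let $\overline D$ be the Borel--Serre bordification of the symmetric space, and let $\overline{e(P)}$ be its closed face for $P$. Both have compactly supported cohomology only in degree $\binom n2$, where it equals $\St(\Z^n)$ and $\St(W)\otimes\St(\Z^n/W)$ respectively \cite{BS73}. By Poincar\'e--Lefschetz duality, restriction from $\overline D$ to $\overline{e(P)}$ takes a cycle in the Tits building to its link at $W$. On apartments, this agrees up to a fixed sign with the $W$-term of the coproduct.

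The cochains of a compact quotient are the coinvariants of the compactly supported cochains upstairs. Moreover, fibre integration identifies the compactly supported cohomology of $\overline{e(P)}$ with that of its quotient by $U(\R)$. So, with $k=\binom n2-j$, the displayed map corresponds to the map
\[\HH_k(\Gamma;\St(\Z^n))\longrightarrow\HH_k\big(\Gamma_L;\St(W)\otimes\St(\Z^n/W)\big)\]
given by the terms of the coproduct in the $\Gamma$-orbit of $W$.

Let $Y$ be the reduction of $W$. Since $U(\Z)\to U(R)$ is surjective, a triple $(V,\alpha,W')$ with $\alpha(W'/NW')=Y$ is determined up to isomorphism by the pairs $(W',\alpha)$ and $(V/W',\alpha)$. Different orbits therefore contribute to different components of $\Delta_Yx$, and each contribution vanishes.
\end{proof}

\section{Primitive and decomposable classes}\label{sec:prim}

In this section, we prove Theorem \ref{thD}. Fix $X\neq0$, and put
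\[\cT_r=\bigoplus_{F\text{ of length }r}\cH(\gr F),\qquad\Delta^{(r)}=(\Delta_F)_F\colon\cH(X)\longrightarrow\cT_r.\]

\subsection{Opposite flags}

Let $\sigma$ be a permutation of $\{1,\dots,r\}$, and let $X=X_1\oplus\dots\oplus X_r$ be a splitting of $F$. Moving $X_i$ to position $\sigma(i)$ gives a splitting of a new flag $F'$. Permuting the tensor factors gives an isomorphism $\cH(\gr F)\to\cH(\gr F')$.

\begin{definition}
Let $T_\sigma\colon\cT_r\to\cT_r$ be the operator whose restriction to $\cH(\gr F)$ is the average of these isomorphisms over all splittings of $F$. We write $T$ for the operator attached to the order-reversing permutation. In that case we call $F$ and $F'$ \emph{opposite}, and we denote the isomorphism by $\iota_{F,F'}$.
\end{definition}

\begin{lemma}\label{lem:contract}
Let $r\geq2$. If $y\in\cT_r$ satisfies $Ty=\pm y$, then $y$ is fixed by $\SL(X)$.
\end{lemma}

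\begin{proof}
Choose a $\GL_m(R)$-invariant Hermitian inner product on each $\cH_k(R^m)$. This gives an inner product on $\cT_r$ for which every $\iota_{F,F'}$ is an isometry. Two opposite flags determine their common splitting and satisfy $|U_F|=|U_{F'}|$. Thus
\[(Ty)_{F'}=\frac1{|U_{F'}|}\sum_{F\text{ opposite to }F'}\iota_{F,F'}(y_F).\]
By convexity, $\|Ty\|^2\leq\|y\|^2$. Equality holds only if, for each $F'$, the vector $\iota_{F,F'}(y_F)$ does not depend on $F$. As $U_{F'}$ acts trivially on $\cH(\gr F')$, this gives
\[y_{uF}=u\cdot y_F\quad\text{whenever $F,F'$ are opposite and $u\in U_{F'}$.}\]
The same identity is trivially true for $u\in U_F$.

Fix opposite flags $F$ and $F'$, and apply these identities to $gF$ and $gF'$. We find that the function $g\mapsto g^{-1}y_{gF}$ on $\SL(X)$ is right invariant under $U_F$ and $U_{F'}$. In a basis adapted to the splitting, these two groups contain all elementary matrices whose indices lie in different blocks. Since $r\geq2$, the other elementary matrices are commutators of these. So the two groups generate $\SL(X)$, and the function is constant.
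\end{proof}

\subsection{The antipode}

For a flag $E$, let $\mu_E\colon\cH(\gr E)\to\cH(X)$ be the average of the product maps over all splittings of $E$. Define
\[S=\sum_E(-1)^{\operatorname{length}(E)}\mu_E\Delta_E.\]
This operator preserves degrees and commutes with $\GL(X)$. The flag of length one contributes $-1$, so the image of $1+S$ consists of decomposable classes.

Let $\mathcal P_r=\ker\Delta^{(r+1)}$. By coassociativity, $\mathcal P_1\subset\dots\subset\mathcal P_n=\cH(X)$. The space $\mathcal P_1$ consists of the primitive classes.

\begin{lemma}\label{lem:antipode}
If $x\in\mathcal P_r$, then $Sx\in\mathcal P_r$ and $\Delta^{(r)}Sx=(-1)^r\,T\Delta^{(r)}x$.
\end{lemma}

\begin{proof}
Fix a flag $E$ with a splitting $X=X_1\oplus\dots\oplus X_s$, and multiply out $\Delta_Ex$ using this splitting. We apply $\Delta_{F'}$ to the result, for a flag $F'$ of length at least $r$.

By \eqref{compat}, we get zero unless every $F'_j$ is a direct sum of summands $F'_j\cap X_i$. In that case, the flags induced by $F'$ on the $X_i$ define a refinement $F$ of $E$. Its graded pieces are the nonzero modules among
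\[X_{ij}=(F'_j\cap X_i)/(F'_{j-1}\cap X_i).\]
The result is obtained from $\Delta_Fx$ by multiplying the factors with the same $j$. The flag $F$ is at least as long as $F'$, and $x\in\mathcal P_r$. So the result vanishes unless both flags have length $r$. This proves that $Sx\in\mathcal P_r$.

When both lengths equal $r$, no multiplication takes place. The graded pieces of $F'$ are those of $F$, rearranged by a permutation $\sigma$ that preserves the order inside each step of $E$. Conversely, $F$, $\sigma$ and the splitting of $E$ determine $F'$. Every splitting of $E$ is induced by the same number of splittings of $F$. Therefore, after averaging, the triple $(F,E,\sigma)$ contributes $T_\sigma\Delta_Fx$, which does not depend on $E$.

Given $F$, the flag $E$ is determined by the set $I\subset\{1,\dots,r-1\}$ of steps that it retains. The condition on $\sigma$ is that $I$ contains $D(\sigma)=\{i\mid\sigma(i)>\sigma(i+1)\}$. Hence
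\[\Delta^{(r)}Sx=\sum_\sigma\Big(\sum_{I\supset D(\sigma)}(-1)^{|I|+1}\Big)T_\sigma\Delta^{(r)}x.\]
The inner sum vanishes unless $\sigma$ reverses the order, in which case it equals $(-1)^r$.
\end{proof}

\subsection{The proof of Theorem \ref{thD}}

\begin{proof}[Proof of Theorem \ref{thD}]
Let $\mathcal P'_r\subset\mathcal P_r$ be the sum of the nontrivial irreducible $\SL(X)$-subrepresentations. Let $r\geq2$. The map $\Delta^{(r)}$ embeds $\mathcal P'_r/\mathcal P'_{r-1}$ in $\cT_r$, and its image contains no nonzero invariant vector. By Lemma \ref{lem:antipode}, the operator $1+S$ acts on this quotient as $1\pm T$. By Lemma \ref{lem:contract} it is injective, and hence bijective. So
\[\mathcal P'_r=(1+S)\mathcal P'_r+\mathcal P'_{r-1}.\]
By induction, every element of $\mathcal P'_n$ is a decomposable class plus a primitive class. Since $\mathcal P'_n$ is a complement to the invariant classes, the theorem follows.
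\end{proof}

\section{Automorphic forms}\label{sec:aut}

In this section, we use constant terms to identify certain subquotients of the space of automorphic forms with induced representations. We write $\times$ for normalized parabolic induction. For a representation $B$, we put $B[t]=B\otimes|\det|^t$ and $B^{\log}=B\otimes\CC[\log|\det|]$.

\subsection{Cuspidal supports}

Let $\pi$ be a cuspidal automorphic representation of $\GL_m(\mathbb A)$, not necessarily unitary. We call $m$ its \emph{rank}. We write $S(\pi)$ for its infinitesimal character, which is a multiset of $m$ numbers.

\begin{definition}
A \emph{support} is a finite set $\Phi$ of cuspidal representations such that $S(\Phi)=\bigcup_{\pi\in\Phi}S(\pi)$ consists of distinct real numbers with integer differences. Its \emph{rank} is $|S(\Phi)|$, and its \emph{midpoint} $z(\Phi)$ is the average of $S(\Phi)$. If $\Phi$ has rank $m$, we let $\cA_\Phi$ be the space of automorphic forms on $\GL_m(\Q)\backslash\GL_m(\mathbb A)$ with cuspidal support $\Phi$.
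\end{definition}

We impose no central character, so $\cA_\Phi$ is closed under multiplication by $\log|\det|$. If $\pi$ belongs to a support, then $\pi[-z(\pi)]$ is unitary and tempered at infinity, and $S(\pi)$ is symmetric about $z(\pi)$ \cite[Lemme 4.9]{Clo90}.

For an ordered partition $\Phi=\Psi_1\sqcup\dots\sqcup\Psi_s$, taking the constant term and projecting to a summand gives a map
\begin{equation}\label{ct}
\cA_\Phi\longrightarrow\cA_{\Psi_1}\times\dots\times\cA_{\Psi_s}.
\end{equation}
An ordering $o$ of $\Phi$ is a partition into singletons, and we then denote this map by $c_o$. The maps $c_o$ are jointly injective \cite[I.3.7]{MW95}.

Let $B$ be a representation of rank $m$ with generalized infinitesimal character $S(\Phi)$. We write
\[\HH^*(B)=\HH^*(\mathfrak{gl}_m,\SO(m);B\otimes E),\]
where $E$ is the irreducible finite-dimensional module with infinitesimal character $-S(\Phi)$. Put $\rho=\{\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2\}$.

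\begin{theorem}[{\cite[Theorem 18]{Fra98}, \cite{FS98}}]\label{thm:comparison}
The space $\bigoplus_{S(\Phi)=\rho}\HH^*(\cA_\Phi)$ is a smooth $\GL_n(\mathbb A_f)$-module. Its vectors of principal level $N$ form the cohomology of $\SL_n(\Z)\backslash(D\times\GL_n(R))$, where $D$ is the symmetric space. In particular, it contains $\HH^*(\Gamma_n(N))$ as an $\SL_n(\widehat\Z)$-submodule.
\end{theorem}

\subsection{Constant terms}

\begin{definition}
A \emph{link} of $\Phi$ is a subset of the form $\{\pi,\pi[1]\}$. Let $\cL$ be the set of links. A \emph{segment} is a subset $\delta=\{\pi,\pi[1],\dots,\pi[u-1]\}$. A link is \emph{increasing} in an ordering of $\Phi$ if $\pi$ precedes $\pi[1]$. The \emph{standard order} on a family of disjoint segments is the order by decreasing midpoint, with ties broken by the largest element of $S(\delta)$.
\end{definition}

By M\oe glin--Waldspurger \cite{MW89}, a segment $\delta$ supports a unique representation $Z(\delta)$ that is square-integrable up to a twist, and no other support does. Its only nonzero cuspidal constant term is the one for the increasing ordering of $\delta$.

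A subset $J\subset\cL$ joins the elements of $\Phi$ into segments $\delta_1,\dots,\delta_b$, which we list in standard order. Put
\[I_J=Z(\delta_1)^{\log}\times\dots\times Z(\delta_b)^{\log}.\]
Let $f_\lambda$ be a flat section of $Z(\delta_1)[\lambda_1]\times\dots\times Z(\delta_b)[\lambda_b]$, and let $\partial$ be a differential operator in $\lambda$ with constant coefficients. The functions $\partial f_\lambda|_{\lambda=0}$ span $I_J$. We send such a function to the \emph{main value} of $\partial\operatorname{Eis}(f_\lambda)$, where $\operatorname{Eis}$ denotes the Eisenstein series. The main value is the constant coefficient of the Laurent expansion along a fixed generic line through $0$. This defines a linear map $E_J\colon I_J\to\cA_\Phi$, which need not be equivariant.

\begin{theorem}[{\cite[Theorem 14]{Fra98}}]\label{thm:span}
We have $\cA_\Phi=\sum_{J\subset\cL}E_J(I_J)$.
\end{theorem}

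Franke's theorem provides a finite filtration of $\cA_\Phi$. Its quotients are spanned by main values of Eisenstein series induced from square-integrable data in the closed positive chamber. In those quotients, data that differ by reordering segments with equal midpoints have the same image. This gives the statement above.

The formula for the constant term of an Eisenstein series \cite[II.1.7]{MW95} has one cuspidal term for each shuffle of the increasingly ordered segments. The elements of $\Phi$ are distinct, so different shuffles belong to different orderings of $\Phi$. We obtain the following two properties.
\begin{enumerate}[label=(E\arabic*)]
\item We have $c_oE_J=0$ unless every link in $J$ is increasing in $o$.
\item Suppose that $o$ lists the increasingly ordered segments one after another, permuted by $w$. Then $c_oE_J(\partial f_\lambda|_0)$ is the main value of $\partial\,c_oM(w,\lambda)f_\lambda$, where $M(w,\lambda)$ is the global intertwining operator.
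\end{enumerate}

\begin{definition}
For $J\subset\cL$, let $\cA_\Phi^J$ be the submodule of forms $f$ such that $c_of=0$ unless every link in $J$ is increasing in $o$. For $K\subset\cL$ disjoint from $J$, put
\[\cA_\Phi^{J,K}=\cA_\Phi^J\Big/\sum_{l\in K}\cA_\Phi^{J\cup\{l\}}.\]
For $\Psi\subset\Phi$, the notation $\cA_\Psi^J$ refers to the links of $J$ contained in $\Psi$.
\end{definition}

\begin{lemma}\label{lem:multi}
We have $\cA_\Phi^J=\bigoplus_{J'\supset J}E_{J'}(I_{J'})$ as vector spaces, and $\cA_\Phi^{J,\cL\setminus J}\cong I_J$ as modules.
\end{lemma}

\begin{proof}
Let $o_J$ list the increasingly ordered segments of $J$ in standard order. The links that are increasing in $o_J$ are exactly those in $J$. By (E1), $c_{o_J}E_{J'}=0$ unless $J'\subset J$. By (E2) with $w=1$, the map $c_{o_J}E_J$ is the cuspidal constant term on $I_J$, which is injective and equivariant.

Let $f=\sum E_{J'}(f_{J'})$, and let $J'$ be minimal with $f_{J'}\neq0$. Then $c_{o_{J'}}f\neq0$. So the sum in Theorem \ref{thm:span} is direct. Moreover, if $f\in\cA_\Phi^J$, then every such minimal $J'$ contains $J$. Together with (E1), this proves the first claim. The map $c_{o_J}$ induces the isomorphism in the second.
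\end{proof}

\begin{proposition}\label{prop:key}
Let $\Phi=\Psi_1\sqcup\dots\sqcup\Psi_s$, let $K$ be the set of links joining different parts, and let $J\subset\cL\setminus K$. Assume the following.
\begin{enumerate}[label=(\alph*)]
\item For each $\{\pi,\pi[1]\}\in K$, the part containing $\pi[1]$ comes first.
\item Let $J\subset J'\subset\cL\setminus K$. Let $w$ rearrange the segments of $J'$ from the standard order to the order that lists them part by part, in standard order within each part. Then $M(w,\lambda)$ is holomorphic and invertible at $\lambda=0$.
\end{enumerate}
Then \eqref{ct} induces an isomorphism $\cA_\Phi^{J,K}\cong\cA_{\Psi_1}^J\times\dots\times\cA_{\Psi_s}^J$.
\end{proposition}

\begin{proof}
By (a) and the transitivity of constant terms, the map \eqref{ct} kills $\cA_\Phi^{\{l\}}$ for $l\in K$. It also sends $\cA_\Phi^{J'}$ into $\cA_{\Psi_1}^{J'}\times\dots\times\cA_{\Psi_s}^{J'}$. By Lemma \ref{lem:multi}, both sides are thus filtered by the sets $J'$ in (b). The graded piece of the source is $I_{J'}$. That of the target is the same product in the rearranged order.

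By (E2) and holomorphy, the map between graded pieces is $\partial f_\lambda|_0\mapsto\partial M(w,\lambda)f_\lambda|_0$. It is triangular with respect to the order of $\partial$, and its diagonal terms are given by $M(w,0)$. So it is bijective.
\end{proof}

\subsection{An intertwining operator}

A segment of characters has the form $\delta=\{\chi[a],\chi[a+1],\dots,\chi[b]\}$, where $\chi$ has finite order. We call $a-\frac12$ and $b+\frac12$ its \emph{ends}.

\begin{lemma}\label{lem:cross}
Let $\delta\cup\{\pi\}$ be a support, where $\delta$ is as above and $\pi$ has rank $2$ and midpoint $z$. Suppose that $S(\delta)$ lies between the two elements of $S(\pi)$, and that both ends of $\delta$ are at distance greater than $1$ from $z$. Then
\[M(s)\colon Z(\delta)[s]\times\pi\longrightarrow\pi\times Z(\delta)[s]\]
is holomorphic and invertible at $s=0$. The same holds for the operator in the reverse direction.
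\end{lemma}

\begin{proof}
The reverse operator is the inverse of $M(s)$, so it suffices to treat $M(s)$. Embed $Z(\delta)$ in $\chi[a]\times\dots\times\chi[b]$. Then $M(s)$ is the restriction of a composite of operators, each of which moves $\pi$ past one character. We normalize the local operators as in \cite[I.1]{MW89}. The normalizing factors telescope, so up to a nowhere vanishing entire function
\[M(s)=\frac{L(s+a-z)}{L(s+b+1-z)}\bigotimes_vN_v(s).\]
Here $L$ is the completed $L$-function of $\chi\otimes\pi[-z]^\vee$. It is entire, and its zeros have real part in $[0,1]$. Both $a-z$ and $b+1-z$ lie outside $[-\frac12,\frac32]$, so the ratio is finite and nonzero at $s=0$. Almost all $N_v$ preserve the normalized spherical vector. It remains to show that each $N_v$ is holomorphic and invertible at $0$.

Suppose first that $v=\infty$ or that $\pi_v$ is supercuspidal. Then $\chi_v[x]\times\pi_v$ is irreducible for every $x\in S(\delta)$. At infinity this is Speh's criterion (see \cite{Moe97}), since $x$ lies between the elements of $S(\pi)$. At a finite place it follows from \cite{Zel80}. Normalized operators on tempered data are holomorphic and nonzero in the closed positive chamber, and the operators in the two directions are mutually inverse. So each factor of $N_v$ is holomorphic and invertible.

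In the remaining case, $v$ is finite and $\pi_v\subset\eta_1\times\eta_2$ for characters $\eta_i$ whose real exponents are within $\frac12$ of $z$. The local factor $L_v(t)$ has poles only for $|\operatorname{Re}t|\leq\frac12$, so we may use the unnormalized operators. For $\eta=\eta_i$, consider
\[Z(\delta)_v\times\eta\longrightarrow\eta\times Z(\delta)_v\]
and its reverse. The relevant Jacquet module of the source has two pieces, on which $\GL_1$ acts by $\eta$ and by $\chi_v[a]$. So the operator is holomorphic if $\eta\neq\chi_v[a]$. Likewise, the reverse operator is holomorphic if $\eta\neq\chi_v[b]$. Their composite is the product of the corresponding scalars for $\GL_2$. With $\omega_x=\chi_v[x]\eta^{-1}$, this product telescopes to a nonzero multiple of
\[\frac{L_v(0,\omega_a)\,L_v(0,\omega_b^{-1})}{L_v(0,\omega_{b+1})\,L_v(0,\omega_{a-1}^{-1})}.\]
The numbers $a-1,a,b,b+1$ are all at distance greater than $\frac12$ from $z$. So both operators are holomorphic, and their composite is a nonzero scalar. Moving past $\eta_1$ and $\eta_2$ in turn and restricting to $\pi_v$ completes the proof.
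\end{proof}

\section{Degree estimates}\label{sec:deg}

In this section, we bound the codimensions in which a support can contribute, and we prove Theorem \ref{thE}. For $B$ of rank $m$, define
\[e(B)=\binom m2-\max\{j\mid\HH^j(B)\neq0\},\]
with $e(B)=\infty$ if the cohomology vanishes. We call a cuspidal representation \emph{heavy} if its rank is at least $2$. A segment is heavy if its members are.

\subsection{Induced representations}

Let $S_1,\dots,S_s$ be disjoint finite sets of real numb'ers. An \emph{inversion} is a pair $(x,y)\in S_i\times S_j$ with $i<j$ and $x<y$. We denote the number of inversions by $\inv(S_1,\dots,S_s)$.

\begin{lemma}\label{lem:degrees}
The following bounds hold.
\begin{enumerate}[label=(\alph*)]
\item Let $\Psi_1\sqcup\dots\sqcup\Psi_s$ be a support, and let $B_i$ be a submodule of $\cA_{\Psi_i}$. Then
\[e(B_1\times\dots\times B_s)\geq\inv\big(S(\Psi_1),\dots,S(\Psi_s)\big)+\sum_ie(B_i).\]
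\item If $\Psi$ is a segment of characters and $J$ is a set of links of $\Psi$, then $e(\cA_\Psi^J)\geq-|J|$.
\item If $\delta$ is a heavy segment of rank $M$, then $e(Z(\delta)^{\log})\geq\max\{0,(M-4)/2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Proof of (a).} Let $\mathfrak u$ be the nilradical of the inducing parabolic. Apply Shapiro's lemma and Kostant's theorem as in \cite[III.3.3]{BW00}. Only one Kostant constituent has the required infinitesimal character, and it occurs in $\mathfrak u$-cohomology in degree $\dim\mathfrak u-\inv$. So every degree in which the induced module has cohomology is of the form
\[\dim\mathfrak u-\inv+\sum_ij_i\quad\text{with }\HH^{j_i}(B_i)\neq0.\]
The claim follows from $\binom m2=\dim\mathfrak u+\sum_i\binom{m_i}2$, where $m_i$ is the rank of $\Psi_i$ and $m=\sum_im_i$.

\emph{Proof of (b).} After twisting, $\cA_\Psi$ is one of the summands in Theorem \ref{thm:comparison}. So $e(\cA_\Psi)\geq0$ by Borel--Serre. A link $l\in J$ separates $\Psi$ into an upper segment $\Psi_1$ and a lower segment $\Psi_2$. Proposition \ref{prop:key} applies with $w=1$ and gives an exact sequence
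\[0\longrightarrow\cA_\Psi^J\longrightarrow\cA_\Psi^{J\setminus\{l\}}\longrightarrow\cA_{\Psi_1}^{J}\times\cA_{\Psi_2}^{J}\longrightarrow0.\]
By induction on $|J|$ and by (a), the last two terms have $e\geq1-|J|$. The long exact sequence gives the claim.

\emph{Proof of (c).} Let $\delta$ consist of $u$ representations of rank $m\geq2$, so that $M=mu$. Let $\varepsilon\in\{0,1\}$ be the parity of $m$. Up to a twist, $Z(\delta)_\infty$ is a cohomological unitary representation attached to the Levi subgroup $\GL_u(\CC)^{\lfloor m/2\rfloor}\times\GL_u(\R)^\varepsilon$ \cite{Spe83,VZ84}. Its cohomology lies in degrees between $d$ and $\binom M2+M-1-d$. Here $d$ is half the difference between the dimensions of the two symmetric spaces, namely
\[d=\tfrac14\big(m(m-1)u^2+(m-\varepsilon)u\big).\]
If $m$ is even, then $d\geq M^2/8+M/4$. If $m$ is odd, then $d\geq(M^2+M)/6$, which is at least as large. Hence
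\[e(Z(\delta)^{\log})\geq d-M+1\geq\frac{(M-2)(M-4)}8.\]
As the left-hand side is an integer or $\infty$, the claim follows.
\end{proof}

\subsection{Supports without gaps}

\begin{definition}
Let $S(\Phi)=\rho$. A \emph{gap} of $\Phi$ is a point halfway between two consecutive elements of $\rho$ such that no $S(\pi)$, for $\pi\in\Phi$, has elements on both sides of it.
\end{definition}

\begin{proposition}\label{prop:nogap}
Let $n\geq2$, and suppose that $\Phi$ has no gap. If $\HH^{\binom n2-k}(\cA_\Phi)\neq0$, then $n\leq4k+4$. If moreover $k=1$, then $n\leq6$.
\end{proposition}

Estimating the modules $I_J$ one at a time is not enough, since $I_J$ can have cohomology in codimension $1$ for arbitrarily large $n$. We instead group these modules so that the Borel--Serre bound in Lemma \ref{lem:degrees}(b) applies.

\begin{proof}
\emph{Step one: strings.} A \emph{string} is a maximal segment of characters in $\Phi$. For a string $\Sigma$, put
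\[\kappa(\Sigma)=\sum_{\pi\text{ heavy}}\min\big\{\#\{x\in S(\pi)\text{ above }S(\Sigma)\},\ \#\{x\in S(\pi)\text{ below }S(\Sigma)\}\big\}.\]
Since there is no gap, $\kappa(\Sigma)\geq1$. We call $\Sigma$ \emph{thin} if $\kappa(\Sigma)=1$.

Suppose that a heavy segment has its midpoint in the convex hull of $S(\Sigma)$. Linked heavy representations have the same number of entries above $S(\Sigma)$, because a step of length one cannot cross $S(\Sigma)$. By symmetry, each member of the segment then has half of its entries on either side.

If $\Sigma$ is thin, it follows that the segment is a single representation $\pi$ of rank $2$. It also follows that $\pi$ is unique and lies in no link. In this case we call $\pi$ the \emph{centre} of $\Sigma$. A link $\{\chi[x],\chi[x+1]\}$ of $\Sigma$ is then \emph{central} if $|x+\frac12-z(\pi)|\leq1$. A thin string has at most three central links, and it has none if it has no centre.

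\emph{Step two: a filtration.} Let $\cL_0$ be the set of non-central links of thin strings. By Lemma \ref{lem:multi}, $\cA_\Phi$ has a filtration whose quotients are the modules $\cA_\Phi^{J,K}$ with $J\sqcup K=\cL\setminus\cL_0$. Choose such a pair with $e(\cA_\Phi^{J,K})\leq k$. Let $\Psi_1,\dots,\Psi_s$ be the segments of $J\cup\cL_0$, in standard order. We claim that
\begin{equation}\label{factor}
\cA_\Phi^{J,K}\cong\cA_{\Psi_1}^J\times\dots\times\cA_{\Psi_s}^J.
\end{equation}

Condition (a) of Proposition \ref{prop:key} is clear. For (b), let $J\subset J'\subset J\cup\cL_0$. Only the parts lying in thin strings can be subdivided by $J'$. By step one, the rearrangement $w$ can only move the centre $\pi$ of a thin string past segments $\delta$ of that string. It does so exactly when $\delta$ and the part $\Psi_i\supset\delta$ lie on different sides of $\pi$ in the standard order. In particular, $\delta\neq\Psi_i$.

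Suppose that such a $\delta$ has an end within distance $1$ of $z=z(\pi)$. By symmetry, assume that it is the lower end. No link of $\cL_0$ lies there, so it is also the lower end of $\Psi_i$. The upper end of $\delta$ must then be at a link of $\cL_0$, and so it exceeds $z+1$. Thus $\delta$ and $\Psi_i$ both have midpoint greater than $z$, a contradiction.

Therefore Lemma \ref{lem:cross} applies to every factor of $M(w,\lambda)$. This proves \eqref{factor}.

\emph{Step three: counting.} Let $\delta_1,\dots,\delta_h$ be the heavy parts. All their links are in $J$, so they contribute the factors $Z(\delta_i)^{\log}$ to \eqref{factor}. Write $M_i$ for their ranks, $e_i=e(Z(\delta_i)^{\log})$, and $t$ for the number of inversions among them. Since there is no gap, the convex hulls of the $S(\delta_i)$ cover that of $\rho$. Two sets whose convex hulls meet have an inversion in either order. Hence $t\geq h-1$.

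A string $\Sigma$ has at least $\kappa(\Sigma)|\Sigma|$ inversions with the heavy parts. Put
\[g(\Sigma)=\kappa(\Sigma)|\Sigma|-\#\{\text{links of $\Sigma$ in $J$}\}.\]
There are three cases:
\begin{itemize}
\item if $\Sigma$ is not thin, then $g(\Sigma)\geq|\Sigma|+1$;
\item if $\Sigma$ is thin and has no centre, then $g(\Sigma)=|\Sigma|$;
\item if $\Sigma$ is thin and has a centre, then $g(\Sigma)\geq\max\{1,|\Sigma|-3\}$.
\end{itemize}
In each case $|\Sigma|\leq4g(\Sigma)$. Applying Lemma \ref{lem:degrees} to \eqref{factor}, we obtain
\begin{equation}\label{count}
k\geq t+\sum_ie_i+\sum_\Sigma g(\Sigma).
\end{equation}
Since $e_i\geq0$ and $M_i\leq2e_i+4$, it follows that
\[n=\sum_iM_i+\sum_\Sigma|\Sigma|\leq4h+2\sum_ie_i+4\sum_\Sigma g(\Sigma)\leq4k+4.\]

Finally, let $k=1$. Then \eqref{count} leaves three possibilities.
\begin{itemize}
\item $h=1$ and there is no string. Then $n=M_1\leq6$.
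\item $h=1$, $e_1=0$, and there is one string $\Sigma$, with $g(\Sigma)=1$. Either $M_1\leq4$ and $|\Sigma|=1$, or $\Sigma$ has a centre, so that $M_1=2$ and $|\Sigma|\leq4$.
\item $h=2$, $t=1$, and there is no string. The sets $S(\delta_i)$ arise by cutting $\rho$ into two intervals and exchanging the two elements next to the cut. Being symmetric, each has exactly two elements, so $n=4$.
\end{itemize}
In all cases $n\leq6$.
\end{proof}

\subsection{The proof of Theorem \ref{thE}}

\begin{proof}[Proof of Theorem \ref{thE}]
Let $x\in\HH^j(\Gamma_n(N))$ be primitive, with $j=\binom n2-k$. Write $x=\sum_\Phi x_\Phi$ using Theorem \ref{thm:comparison}. We will show that every $x_\Phi$ is fixed by $\SL_n(\widehat\Z)$.

A gap divides $\Phi$ into an upper part $\Phi^+$ and a lower part $\Phi^-$. We first observe that $x_\Phi$ is killed by
\begin{equation}\label{gapmap}
\HH^j(\cA_\Phi)\longrightarrow\HH^j(\cA_{\Phi^+}\times\cA_{\Phi^-}).
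\end{equation}
Indeed, apply Theorem \ref{thm:comparison}, which holds for any algebraic coefficients, to the Levi subgroup of a maximal parabolic. The cohomology of the corresponding boundary faces is then the direct sum of the groups $\HH^j(\cA_{\Psi_1}\times\cA_{\Psi_2})$. Restriction to these faces is induced by the constant term \cite[\S1]{Sch83}. As in Lemma \ref{lem:degrees}(a), the summands without inversions are those that come from $\mathfrak u$-cohomology in top degree. Integration along the fibre is injective on their sum and kills the other summands. So the observation follows from Lemma \ref{lem:boundary}.

Proposition \ref{prop:key} applies to $\Phi=\Phi^+\sqcup\Phi^-$ with $w=1$. A link joining $\Phi^+$ and $\Phi^-$ must consist of two characters adjacent to the gap. We distinguish three cases.

\smallskip\noindent\textbf{Case 1.} $\Phi$ has no gap. Then $x_\Phi=0$ by Proposition \ref{prop:nogap}.

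\smallskip\noindent\textbf{Case 2.} Some gap is not crossed by a link. Then \eqref{gapmap} is an isomorphism, so $x_\Phi=0$.

\smallskip\noindent\textbf{Case 3.} There is a gap, and every gap is crossed by a link. The entries adjacent to a gap then belong to characters, so the neighbouring halfway points are gaps too. By induction, $\Phi=\{\chi[x]\mid x\in\rho\}$ for a single character $\chi$.

Let $\mathcal K$ be the intersection of the kernels of the maps \eqref{gapmap}. It is a $\GL_n(\mathbb A_f)$-module that contains $x_\Phi$. For each link $l$, Proposition \ref{prop:key} shows that $\mathcal K$ lies in the image of $\HH^j(\cA_\Phi^{\{l\}})$.

Fix a prime $p$, and let $\tau$ be an irreducible $\GL_n(\Q_p)$-subquotient of $\mathcal K$. By Lemma \ref{lem:multi}, for each $l$ there is a set $J\ni l$, with segments $\delta_1,\dots,\delta_b$, such that $\tau$ is a constituent of $Z(\delta_1)_p\times\dots\times Z(\delta_b)_p$.

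By \cite[Section 2]{Zel80}, the principal series with support $\Phi$ at $p$ has pairwise non-isomorphic constituents $\tau_{J'}$, indexed by the subsets $J'\subset\cL$. The product above contains exactly those with $J'\supset J$. It follows that $\tau=\tau_{\cL}=\chi_p\circ\det$. Since smooth representations of compact groups are semisimple, $\SL_n(\Z_p)$ acts trivially on $\mathcal K$. This holds for every $p$, which completes the proof.
\end{proof}

\section{Generation degree}\label{sec:proofs}

In this section, we combine Theorems \ref{thD} and \ref{thE} to prove the main results.

\subsection{The proofs of Theorems \ref{thA} and \ref{thC}}

Let $\mathcal I\subset\cH$ be the ideal generated by the classes of rank one. These classes all have degree $0$.

\begin{proposition}\label{prop:ideal}
If $X$ has rank $n>6k$, then $\cH_k(X)\subset\mathcal I$.
\end{proposition}

\begin{proof}
For $k=0$, this holds because $\St(\Z^n)$ is spanned by the apartments of integral bases \cite{AR79}. Let $k\geq1$, and argue by induction on $n$.

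If $k\geq2$, then $n>6k\geq4k+4$. If $k=1$, then $n>6$. By Theorem \ref{thE}, every primitive class in $\cH_k(X)$ is therefore invariant. By \eqref{components} and transfer, the invariant classes form a sum of copies of $\HH^{\binom n2-k}(\SL_n(\Z))$. This group vanishes by \eqref{CFP}, as proved in \cite{Den26}. So Theorem \ref{thD} shows that every class is decomposable.

Consider a product $x_1x_2\in\cH_k(X)$, where $x_i$ has rank $n_i<n$ and degree $k_i$. Then $n_i>6k_i$ for some $i$. By induction, $x_i\in\mathcal I$, and hence $x_1x_2\in\mathcal I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
For $k=0$ the statement follows from \cite{AR79}, so assume that $k\geq1$. For $\Gamma=\Gamma_n(N)$, it is Proposition \ref{prop:ideal} restricted to one component of \eqref{components}.

In general, since $n\geq3$, the group $\Gamma$ contains $\Gamma_n(N)$ for some $N\geq3$ \cite{BLS64}. By transfer, the map
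\[\HH_k(\Gamma_n(N);\St(\Z^n))\longrightarrow\HH_k(\Gamma;\St(\Z^n))\]
is surjective. It is compatible with products, so the statement for $\Gamma$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
The group $\GL_n(\Z)$ acts transitively on the decompositions $\Z^n=W\oplus\Z v$. So for $\Gamma=\Gamma_n(N)$, the map in Theorem \ref{thC} has the same image as $\Ind_{G_{n-1}}^{G_n}M_{n-1}\to M_n$.
\end{proof}

\begin{remark}
Theorem \ref{thC} turns vanishing in top degree into vanishing in every codimension. For example, let $\Gamma$ be the stabilizer of a vector modulo a prime $p$. By iteration, $\HH_k(\Gamma;\St(\Z^n))$ is spanned by products for decompositions $W\oplus W'$ with $W$ of rank $6k$. These products factor through the coinvariants of $\St(W')$ under $\Gamma\cap\SL(W')$. The coinvariants vanish when $W'$ has rank at least $p+2$, by \cite[Section 3]{AM26} and \cite{LS76}. Hence $\HH^{\binom n2-k}(\Gamma_{0,n}(p);\Q)=0$ for $n\geq6k+p+2$.
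\end{remark}

\subsection{The proof of Theorem \ref{thB}}

\begin{proof}[Proof of Theorem \ref{thB}]
We may assume that $k\geq1$. Let $X=X_1\oplus\dots\oplus X_k$ with each $X_i$ of rank $2$, and let $F$ be the flag of partial sums. It suffices to show that $\cH_k(X)\not\subset\mathcal I$. Let $\phi$ be the projection of $\Delta_F$ to $\bigotimes_i\cH_1(X_i)$.

Since $\HH_1(\Gamma_2(N);\St(\Z^2))\cong\HH^0(\Gamma_2(N))\neq0$, we can choose nonzero classes $x_i\in\cH_1(X_i)$. By \eqref{compat},
\[\phi(x_1\cdots x_k)=x_1\otimes\dots\otimes x_k\neq0.\]
Now let $x$ be a multiple of a class of rank one. By \eqref{compat} again, each term of $\phi(x)$ has a factor in some $\cH_1(X_i)$ that is a product of two classes of rank one. Such a product has degree $0$, so this factor is zero. Thus $\phi$ vanishes on $\mathcal I$, and $x_1\cdots x_k\notin\mathcal I$.
\end{proof}

\end{document}
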